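\documentclass[12pt]{article}
\usepackage{amssymb, amsmath}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newenvironment{proof}{{\bf Proof}:}{\vskip 5mm }
\newtheorem{proposition}{Proposition}[subsection]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{cor}[proposition]{Corollary}
\newtheorem{problem}[proposition]{Problem}
\newcommand{\zz}{{\bf Z}}
\newcommand{\qq}{{\bf Q}}
\newcommand{\ff}{{\bf F}}
\newcommand{\LL}{{\bf L}}
\newcommand{\oo}{\otimes}
\newcommand{\sr}{\rightarrow}

\begin{center}
{\Large\bf On numerical equivalence modulo $p$}\\
\vskip 4mm
{}
\end{center}
\tableofcontents

\subsection{Introduction}
One of Grothendieck's standard conjectures predicts that a numerically
trivial algebraic cycle has zero class in each of the classical
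cohomology theories with coefficients of characteristic zero. A weaker
statement is known. By the theorems of Jannsen \cite{J} and Deligne
\cite{D}, there is {\em some} $\zz/2$-graded cohomology theory, with
cycle classes, the K\"unneth formula and Poincar\'e duality, whose
homological equivalence is numerical equivalence. We consider the same
statement with finite coefficients. A cycle on a smooth projective
variety is {\em numerically trivial modulo $p$} if all its
intersection numbers are divisible by $p$.
\begin{problem}
\label{prob}
Let $k$ be a field and $p$ a prime. Is there a Weil theory modulo $p$
on smooth projective varieties over $k$ in which the cycles with zero
class are exactly those that are numerically trivial modulo $p$?
\end{problem}
Here a Weil theory is only required to be $\zz/2$-graded, and it may
have coefficients in any field of characteristic $p$ (Definition
\ref{weil}). We solve the problem for all $k$ and $p$, including
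$p=char(k)$. The answer does not depend on $k$.
\begin{theorem}
\label{intromain}
Such a theory exists if and only if $p=2$ or $p=3$.
\end{theorem}
Call a variety {\em $p$-anisotropic} if the degrees of all its closed
points are divisible by $p$. Over the real numbers, the functor
$X\mapsto H^*(X({\bf R}),\ff_2)$ vanishes exactly on the
$2$-anisotropic varieties. Theorem \ref{intromain} determines how far
this example can be generalized.
\begin{theorem}
\label{introiso}
If $p\le 3$, then over every field there is a Weil theory modulo $p$
which vanishes exactly on the $p$-anisotropic varieties. If $p\ge 5$
and $k=k'(t_1,t_2,\dots)$ with $char(k')=0$, then no Weil theory modulo
$p$ over $k$ vanishes on all $p$-anisotropic varieties.
\end{theorem}

Numerical equivalence modulo $p$ has been studied mainly by Vishik, in
connection with his isotropic motives \cite{V1}. Over the fields in
the second part of Theorem \ref{introiso} he proved that the
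numerically trivial cycles are exactly those which come from
$p$-anisotropic varieties \cite[Theorem 4.12]{V2}. Numerical motives
modulo $p$ therefore form the heart of a weight structure on the
isotropic motivic category. He showed later that the comparison fails
modulo higher powers of $p$ \cite{V3}. Problem \ref{prob} asks whether
this heart is super-Tannakian. I have not seen the problem formulated
or answered in print.

Both halves of our proof are short, and both depend on ideas from
representation theory. The existence for $p\le 3$ is Jannsen's
semisimplicity argument, in the form given in \cite{AK} and \cite{EO},
combined with a deep theorem of Coulembier, Etingof and Ostrik
\cite{CEO}. For $p\ge 5$, symmetric tensor categories without a super
fiber functor were constructed from representations of $SL_2$ by
Gelfand and Kazhdan \cite{GK} and by Georgiev and Mathieu \cite{GM}. We
show that their obstruction occurs in motives of abelian varieties over
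every field. The vanishing of traces which we use is the simplest case
of an observation of Benson and Carlson \cite{BC}. Over a finite field
there is no elliptic curve with monodromy $SL_2$. There we use instead
a lattice on which an element of a torus becomes unipotent modulo $p$.

\vskip 2mm
\noindent
The paper is organized as follows. Section \ref{sec1} contains the
definitions and a lemma on change of the base field. In Section
\ref{sec2} we construct a theory with values in the Verlinde category.
In Section \ref{sec3}, which is independent of Section \ref{sec2}, we
construct the motive that gives the obstruction. Section \ref{sec4}
contains the proofs of the two theorems and some corollaries, among
them a formula for the numerical Chow groups of the powers of an
elliptic curve. The appendix records a specialization lemma.

\subsection{Weil theories modulo $p$}
\label{sec1}
The goal of this section is to fix notation and to prove Proposition
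\ref{base}. Let $Ch(X)=CH^*(X)/p$, and let $Ch_{num}(X)$ be its quotient
by the numerically trivial classes. Let $Chow(k)$ be the category of
contravariant Chow motives over $k$ with coefficients in $\ff_p$. It is
a rigid symmetric monoidal category. We write $h(X)$ for the motive of
$X$ and $\LL$ for the Lefschetz motive.

A morphism $f:M\sr N$ is numerically trivial if and only if $tr(gf)=0$
for all $g:N\sr M$. Such morphisms form a tensor ideal. We denote the
pseudo-abelian envelope of the quotient category by $Num(k)$.
\begin{definition}
\label{weil}
A Weil theory modulo $p$ over $k$ is an additive symmetric monoidal
functor $H$ from $Chow(k)$ to the category of finite dimensional super
vector spaces over a field $K$ of characteristic $p$. It is called
numerical if it takes numerically trivial morphisms to zero.
\end{definition}
Every such functor preserves traces, so $H(f)=0$ always implies that
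$f$ is numerically trivial. Thus Problem \ref{prob} asks for a
numerical Weil theory. A numerical theory extends to $Num(k)$.

Weil theories exist for all $k$ and $p$. If $p\ne char(k)$, one may
take $H^*_{et}(X_{\bar k},\ff_p)$, after a choice of a primitive $p$-th
root of unity. If $p=char(k)$, one may take the Hodge cohomology of
$X_{\bar k}$, graded by the parity of the total degree, with the action
of correspondences constructed in \cite{CR}. The rank of an
intersection matrix is therefore bounded by the dimension of a
cohomology space. Hence all groups of morphisms in $Num(k)$ are finite,
and the Krull--Schmidt theorem holds in $Num(k)$.

For $j<p$ we write $S^jM$ and $\Lambda^jM$ for the images of the
symmetrizing and the antisymmetrizing projectors on $M^{\oo j}$. They
are preserved by additive symmetric monoidal functors.
\begin{proposition}
\label{base}
Let $p$ be odd, and let $L/k$ be a Galois extension of degree prime to
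$p$. If there is a numerical Weil theory over $k$, then there is one
over $L$.
\end{proposition}
\begin{proof}
Let $H$ be such a theory over $k$. We may assume that $K$ is
algebraically closed. The superalgebra $B=H(Spec(L))$ is
supercommutative. It is non-zero, because the trace of its identity is
$[L:k]$. Its odd elements are nilpotent, so there is an even
homomorphism of algebras $B\sr K$.

A smooth projective variety $X$ over $L$ is also smooth and projective
over $k$. The space $H(X)$ is a $B$-module, and correspondences over $L$
act $B$-linearly. Set
$$H_L(X)=H(X)\oo_BK.$$
The diagonal of $Spec(L)\times_kSpec(L)$ is open and closed. It defines
an idempotent $e\in B\oo B$ such that multiplication identifies
$e(B\oo B)$ with $B$. Its preimage in $X\times_kY$ is $X\times_LY$, and
so
$$H(X\times_LY)=e(H(X)\oo H(Y))=H(X)\oo_BH(Y).$$
Thus $H_L$ is symmetric monoidal. It extends to direct summands and
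takes the Lefschetz motive to the invertible object $H(\LL)$, so it
extends to $Chow(L)$. Finally $deg_k=[L:k]\,deg_L$. A cycle on
$X\times_LY$ which is numerically trivial over $L$ is therefore
numerically trivial on $X\times_kY$, and it acts by zero.
\end{proof}

\subsection{A theory with values in the Verlinde category}
\label{sec2}
In this section we prove Theorem \ref{ver}. Let $K$ be an algebraically
closed field of characteristic $p$. A morphism $f$ in a rigid symmetric
monoidal category is called {\em negligible} if $tr(gf)=0$ for all $g$.
The Verlinde category $Ver_p$ is the quotient of the category of finite
dimensional representations of $\zz/p$ over $K$ by the negligible
morphisms. The category $Ver_2$ is that of vector spaces, and $Ver_3$
is that of super vector spaces (see \cite{O}).
\begin{theorem}
\label{ver}
For any $k$ and $p$ there are a field $K$ as above and an additive
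symmetric monoidal functor $Chow(k)\sr Ver_p$ which annihilates exactly
the numerically trivial morphisms.
\end{theorem}
\begin{proof}
We use two published results. The first one is \cite[Theorem 2.6]{EO};
see also \cite{AK}.
\begin{theorem}
\label{ss}
Let $\cal C$ be a pseudo-abelian $K$-linear rigid symmetric monoidal
category with finite dimensional spaces of morphisms and
$End({\bf 1})=K$. Assume that nilpotent endomorphisms have trace zero.
Then the quotient $\bar{\cal C}$ of $\cal C$ by the negligible
morphisms is a semisimple tensor category. Its simple objects are the
indecomposable objects of $\cal C$ of non-zero dimension, and the other
indecomposable objects become zero.
\end{theorem}
The second one is the semisimple case of \cite[Theorem 1.1]{CEO}.
\begin{theorem}[Coulembier--Etingof--Ostrik]
\label{ceo}
Let $\cal D$ be a semisimple symmetric tensor category over $K$. Assume
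that for every object $X$ the length of $X^{\oo n}$ grows at most
exponentially with $n$. Then there is a faithful $K$-linear symmetric
monoidal functor ${\cal D}\sr Ver_p$.
\end{theorem}
Choose any Weil theory $H$ over $k$ with an algebraically closed field
of coefficients $K$. Consider the category with the same objects as
$Chow(k)$ in which the morphisms from $M$ to $N$ are the $K$-linear
combinations of the maps $H(f):H(M)\sr H(N)$. Let $\cal C$ be its
pseudo-abelian envelope. It is rigid, and $H$ defines a faithful
symmetric monoidal functor from $\cal C$ to super vector spaces. A
nilpotent even operator has supertrace zero, so Theorem \ref{ss}
applies.

The object $X^{\oo n}$ of $\cal C$ is a sum of at most $(\dim_KH(X))^n$
indecomposable objects. Hence Theorem \ref{ceo} applies to
$\bar{\cal C}$, and we get functors
$$Chow(k)\sr{\cal C}\sr\bar{\cal C}\sr Ver_p.$$
The last one is faithful. The composition therefore annihilates $f$ if
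and only if $H(f)$ is negligible in $\cal C$. Since the maps $H(g)$ span
the morphisms in $\cal C$ between Chow motives, this means that
$tr(gf)=0$ for every morphism $g$ in $Chow(k)$.
\end{proof}

\subsection{A motive with a vanishing symmetric and exterior power}
\label{sec3}
Everywhere in this section $p\ge 5$. Our goal is the following result.
\begin{theorem}
\label{motive}
Every prime field has a finite Galois extension $k_0$ of degree prime
to $p$ with the following property. For any field $L\supset k_0$ there
is an object $M$ of $Num(L)$ such that
$$tr(Id_M)=-2,\qquad S^3M=0,\qquad \Lambda^{p-1}M=0.$$
\end{theorem}
\begin{proof}
For an abelian variety $A$ over $k_0$ we use the following integral
cohomology ${\cal H}^*(A)$ of $A_{\bar k_0}$. In characteristic zero it
is singular cohomology with coefficients in $\zz$. In characteristic
$\ell\ne 0,p$ it is etale cohomology with coefficients in $\zz_p$. In
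characteristic $p$ it is crystalline cohomology with coefficients in
$W=W(\bar{\ff}_p)$; see \cite{GiM} for the cycle classes. In all cases
${\cal H}^*(A)$ is the exterior algebra of the free module
${\cal H}^1(A)$, and it computes intersection numbers. In particular a
correspondence on a power of $A$ which acts by zero on cohomology modulo
$p$ is numerically trivial modulo $p$ over $\bar k_0$.
\begin{lemma}
\label{data}
One can choose $k_0$, an abelian variety $A$ over $k_0$, a
correspondence $e\in End_{Chow(k_0)}(h(A))$, a two-dimensional subspace
$V\subset{\cal H}^1(A)/p$ and a unipotent operator $g\ne 1$ on $V$ such
that
\begin{enumerate}
\item $e$ acts on ${\cal H}^*(A)/p$ as a projector with image $V$;
\item for every $m$ and every $f\in End_{Chow(\bar k_0)}(h(A^m))$, the
operator $e^{\oo m}fe^{\oo m}$ on $V^{\oo m}$ commutes with $g^{\oo m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
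Our varieties will have dimension at most $2$. Let $n$ be a primitive
root modulo $p$. Multiplication by $n$ acts on ${\cal H}^i(A)$ by $n^i$.
Since $p-1\ge 4$, we have $n^i\not\equiv n$ modulo $p$ for $i=0,2,3,4$.
Thus
$$e_1=\prod_{i=0,2,3,4}\frac{[n]^*-n^i}{n-n^i}$$
is a correspondence modulo $p$ which acts as the projector onto
${\cal H}^1(A)/p$.

\vskip 2mm
\noindent
{\em Characteristic zero.} Let $k_0=\qq$, let $A$ be an elliptic curve
without complex multiplication, and let $e=e_1$. The Hodge group of $A$
is $SL_2$. Hence algebraic classes on the powers of $A$ are invariant
under $SL({\cal H}^1(A))\cong SL_2(\zz)$. We take for $g$ the reduction
of $\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$.

\vskip 2mm
In positive characteristic we use the following observation. Let
$\varphi$ be the Frobenius endomorphism of $A$. Let $U$ be a summand of
rank $2$ in a $\varphi$-stable direct sum decomposition of
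${\cal H}^*(A)$. Suppose that the ratio $\alpha/\beta$ of the
eigenvalues of $\varphi$ on $U$ is not a root of unity. An integral
correspondence $f$ of degree zero on $A^m_{\bar k_0}$ is defined over a
finite field, so it commutes with $(\varphi^N)^{\oo m}$ for some $N>0$.
The same is then true of its component $f_U:U^{\oo m}\sr U^{\oo m}$.

Extend scalars and choose an eigenbasis $u,v$ of $U$. The numbers
$\alpha^{Ni}\beta^{N(m-i)}$, $0\le i\le m$, are distinct. Hence $f_U$
preserves the span of the tensor monomials with exactly $i$ factors
$u$. If $\gamma$ is an operator on $U$ which commutes with $\varphi$,
then $\gamma$ is diagonal in this basis, and $\gamma^{\oo m}$ is scalar
on each of these spans. Therefore
\begin{equation}
\label{comm}
f_U\,\gamma^{\oo m}=\gamma^{\oo m}f_U.
\end{equation}
It remains to find $A$, $U$ and $\gamma$ such that the projector onto
$U/p$ is algebraic and the reduction $g$ of $\gamma$ is unipotent and
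different from $1$. The elliptic curves with prescribed traces used
below exist by Deuring's theorem (see \cite[Theorem 4.1]{W}).

\vskip 2mm
\noindent
{\em Characteristic $\ell\ne 0,p$.} Let $E$ be an elliptic curve over
$\ff_\ell$ with trace of Frobenius $1$. It is ordinary, so the ratio of
the eigenvalues of its Frobenius $\varphi$ is not a root of unity. Let
$T$ be its $p$-adic Tate module. The ring $\qq_p[\varphi]\cap End(T)$
is a saturated sublattice of rank $2$ in $End(T)$. It thus has the form
$\zz_p[\psi]$, where $\psi$ is not scalar modulo $p$.

Suppose first that $\psi$ has a repeated eigenvalue modulo $p$, and let
$c\in\zz_p$ be a lift of it. Then $\psi-c$ is non-zero and nilpotent
modulo $p$. We take $k_0=\ff_\ell$, $A=E$, and for $\gamma$ the
transpose of $1+\psi-c$.

Otherwise $\ff_p[\psi]$ is an etale algebra, and so the order $r$ of
$\varphi$ on $T/p$ is prime to $p$. Let $k_0=\ff_{\ell^r}$. Choose a line
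in $T/p$ which is not stable under $\psi$, and let $T'\subset T$ be its
preimage. It is stable under $\varphi^r$, so it is the Tate module of an
elliptic curve $A$ over $k_0$ isogenous to $E$. We have
$$p\psi\,T'\subset pT\subset T',\qquad
p\psi\,T'\not\subset pT',\qquad
(p\psi)^2T'\subset p^2T\subset pT'.$$
Thus $p\psi$ is non-zero and nilpotent on $T'/p$. We take for $\gamma$
the transpose of $1+p\psi$. In both cases $U={\cal H}^1(A)$ and $e=e_1$.

\vskip 2mm
\noindent
{\em Characteristic $p$.} Let $E_1,E_2$ be elliptic curves over $\ff_p$
with traces of Frobenius $1$ and $2$. They are ordinary. Let
$\alpha,\beta\in\zz_p^*$ be the unit roots of their Frobenius
polynomials. Then
$$\qq(\alpha)=\qq(\sqrt{1-4p}),\qquad\qq(\beta)=\qq(\sqrt{1-p}).$$
These fields are different. Indeed, the greatest common divisor of
$4p-1$ and $p-1$ divides $3$. If their product were a square, then
either $4p-1$ would be a square, which is impossible modulo $4$, or we
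would have $4p-1=3a^2$ and $p-1=3b^2$. The latter gives $a^2-4b^2=1$
and hence $b=0$. Now an equality $\alpha^N=\beta^N$ with $N>0$ would
force $\alpha^N$ to be rational, so equal to $\pm p^{N/2}$. This is
impossible for a $p$-adic unit. Thus $\alpha/\beta$ is not a root of
unity.

Let $k_0=\ff_{p^{p-1}}$. Each $E_i$ has a point $P_i$ of order $p$ over
$k_0$. Set
$$A=(E_1\times E_2)/\langle(P_1,P_2)\rangle.$$
The Tate module $T=\varprojlim A[p^j](\bar k_0)$ has a basis
$$(t_1,0),\qquad p^{-1}(t_1,t_2),$$
where $t_i$ is a generator of the corresponding module for $E_i$ which
lifts $P_i$. The operator $\nu(x,y)=(px,0)$ takes the second basis vector
to the first one and multiplies the first one by $p$. It is therefore
non-zero and nilpotent on $T/p$. It commutes with the Frobenius
$\varphi$ of $A$.

Let $U=Hom(T,\zz_p)\oo W$ be the part of slope zero in ${\cal H}^1(A)$,
and let $\gamma$ be the transpose of $1+\nu$. The eigenvalues of
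$\varphi$ on $U$ are $\alpha^{p-1}$ and $\beta^{p-1}$. The operator
$\varphi$ has finite order on $U/p$, and it is zero modulo $p$ on the
part of slope one. For a suitable $N>0$ the correspondence
$e=e_1(\varphi^*)^N$ is thus the projector onto $V=U/p$.
\end{proof}
{\bf (Proof of Theorem \ref{motive} continues)} By Lemma \ref{spec}, a
correspondence over $k_0$ which is numerically trivial over $\bar k_0$
is numerically trivial over $L$. This applies to $e^2-e$, so $e$ defines
an object $M$ of $Num(L)$. The space $V$ lies in odd degree, and the
Lefschetz formula gives $tr(Id_M)=-2$.

For the same reason, the projector which defines $S^3M$ has image in
cohomology equal to the third exterior power of the ordinary vector
space $V$. This is zero, and hence $S^3M=0$.

Let $\epsilon$ be the projector which defines $\Lambda^{p-1}M$. Its
image in cohomology is the ordinary symmetric power $Sym^{p-1}V$, of
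dimension $p$. Choose a basis $x,y$ of $V$ with $gx=x$ and $gy=x+y$.
Then
$$(g-1)^{p-1}y^{p-1}=(p-1)!\,x^{p-1}\ne 0,$$
so $g$ acts on $Sym^{p-1}V$ as a single Jordan block. Let $f$ be any
endomorphism of $h(A^{p-1})$ over $\bar k_0$. By Lemma \ref{data}(2), the
operator $\epsilon f\epsilon$ on $Sym^{p-1}V$ commutes with this block,
so it is a polynomial in $g$. It therefore has one eigenvalue, of
multiplicity $p$, and its trace is zero. By the Lefschetz formula
$tr(f\epsilon)=0$. Thus $\epsilon$ is numerically trivial over
$\bar k_0$, and $\Lambda^{p-1}M=0$.
\end{proof}

\subsection{Main theorem}
\label{sec4}
We can now prove Theorem \ref{intromain} in the following form.
\begin{theorem}
\label{main}
For any field $k$, a numerical Weil theory modulo $p$ over $k$ exists if
and only if $p\le 3$.
\end{theorem}
\begin{proof}
For $p\le 3$ the functor of Theorem \ref{ver} is such a theory.

Let $p\ge 5$, and suppose that there is a numerical Weil theory over
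$k$. Let $k_0$ be as in Theorem \ref{motive}. The compositum $L=kk_0$ is
a Galois extension of $k$ of degree prime to $p$. By Proposition
\ref{base} there is a numerical Weil theory $H$ over $L$. Let $M$ be the
object of Theorem \ref{motive}. If $v\in H(M)$ is even, then $v^{\oo 3}$
lies in $H(S^3M)=0$. If $v$ is odd, then $v^{\oo(p-1)}$ lies in
$H(\Lambda^{p-1}M)=0$. Hence $H(M)=0$. This is impossible, because $H$
preserves traces and $tr(Id_M)=-2\ne 0$.
\end{proof}
\begin{cor}
Theorem \ref{introiso} holds.
\end{cor}
\begin{proof}
Let $p\le 3$, and let $H$ be a numerical theory. If $X$ is
$p$-anisotropic, then so is $X\times X$. The diagonal is then
numerically trivial, and $H(X)=0$. Otherwise $X$ has a zero-cycle of
degree prime to $p$. The unit motive is then a summand of $h(X)$, and
$H(X)\ne 0$.

Now let $k=k'(t_1,t_2,\dots)$ be of characteristic zero. By
\cite[Theorem 4.12]{V2}, every numerically trivial class in $Ch(X)$ is a
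sum of push-forwards from smooth projective $p$-anisotropic varieties. A
Weil theory which vanishes on these varieties is therefore numerical,
and so $p\le 3$.
\end{proof}
The motive of Section \ref{sec3} also leads to explicit computations.
\begin{cor}
Let $p\ge 5$, let $k$ be a field of characteristic zero, and let $E$ be
an elliptic curve over $\qq$ without complex multiplication.
\begin{enumerate}
\item For every $n\ge 0$ one has
$$\dim_{\ff_p}Ch_{num}(E^n_k)=\frac{2}{p}\sum_{j=1}^{p-1}
\sin^2\Big(\frac{\pi j}{p}\Big)\Big(2+2\cos\frac{\pi j}{p}\Big)^n.$$
\item The Lefschetz motive is the tensor square of an invertible object
of $Num(k)$.
\end{enumerate}
\end{cor}
\begin{proof}
We have $h(E)={\bf 1}\oplus M\oplus\LL$, where $M$ is the motive of
Theorem \ref{motive}. The cup product gives $S^2M\cong\LL$. Set
$T_j=\Lambda^jM$. For $1\le j\le p-2$, the group algebra of the
symmetric group on $j+1$ letters over $\ff_p$ is semisimple. By Pieri's
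rule, $M\oo T_j$ is the sum of $T_{j+1}$ and the Schur functor of $M$ of
shape $(2,1^{j-1})$. The latter is isomorphic to $S^2M\oo T_{j-1}$,
because the only other possible summand of this product has shape
$(3,1^{j-2})$ and vanishes together with $S^3M$. Thus
\begin{equation}
\label{cg}
M\oo T_j\cong T_{j+1}\oplus(\LL\oo T_{j-1}),\qquad T_{p-1}=0.
\end{equation}
For $0<j\le p-2$ the representation $Sym^jV$ of $SL_2(\ff_p)$ is
irreducible and non-trivial. Algebraic classes are invariant, so
$Hom(\LL^i,T_j)=0$ for all $i$. Hence the dimension of $Ch_{num}(E^n_k)$
is the number of Tate twists of $T_0$ in the decomposition of
$h(E)^{\oo n}$ given by (\ref{cg}). This is the $(0,0)$ entry of
$(2+\Gamma)^n$, where $\Gamma$ is the adjacency matrix of the path with
vertices $0,\dots,p-2$. The eigenvalues of $\Gamma$ are $2\cos(\pi j/p)$,
$1\le j\le p-1$, with orthonormal eigenvectors
$$\Big(\sqrt{2/p}\,\sin\frac{\pi j(i+1)}{p}\Big)_{0\le i\le p-2}.$$
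This proves the first statement.

By induction on $j$, using (\ref{cg}) and the Krull--Schmidt theorem,
we get
$$T_{p-2}\oo T_j\cong\LL^j\oo T_{p-2-j},\qquad 0\le j\le p-2.$$
In particular $T_{p-2}^{\oo 2}\cong\LL^{p-2}$. The tensor square of
$T_{p-2}\oo\LL^{(3-p)/2}$ is therefore $\LL$.
\end{proof}

\subsection{Appendix. Specialization of intersection numbers}
We record the standard fact used in Section \ref{sec3}.
\begin{lemma}
\label{spec}
Let $z$ be a cycle on a smooth projective variety $X$ over $k_0$. If $z$
is numerically trivial modulo $p$ over $\bar k_0$, then it is so over
every extension $L$ of $k_0$.
\end{lemma}
\begin{proof}
Intersection numbers do not change under extension of scalars, so we
may assume that $L$ contains $\bar k_0$. A cycle $y$ on $X_L$ comes from
the generic fiber of a cycle $Y$ on $X\times S$, where $S$ is a smooth
connected variety over $\bar k_0$. Let $Y_s$ be the Gysin restriction of
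$Y$ to the fiber over a point $s\in S(\bar k_0)$. By conservation of
number \cite[\S 10.2]{F}, we have $deg(z\cdot y)=deg(z\cdot Y_s)$. The
latter is divisible by $p$.
\end{proof}

\end{document}
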